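\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.5in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Tr}{\mathrm{Tr}}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Optimal simultaneous averaging over subfactors of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N\subseteq M$ be a finite index inclusion of II$_1$ factors. We show that all the elements of $M$ orthogonal to $N'\cap M$ are simultaneously shrunk in norm, by the factor $2\sqrt{n-1}/n$, by a net of pavings with $n$ projections from $N$, and that no averaging with $n$ unitaries does better. This computes Popa's paving size for finite sets, which turns out not to depend on the subfactor. The proof rests on a norm version of Popa's free independence theorem, which also shows that irreducible subfactors of finite index are selfless inclusions.
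\end{abstract}

\maketitle

\section{Introduction}

Let $N\subseteq M$ be an inclusion of II$_1$ factors with trace $\tau$. Let $E\colon M\to N'\cap M$ be the trace preserving conditional expectation. By a unitary mixing operator of length $n$ we mean a convex combination
\[
T=\sum_{j=1}^n t_j\Ad_{u_j},
\]
where $u_1,\ldots,u_n$ are unitaries of $M$. By a paving operator of size $n$ over $N$ we mean a map $Tx=\sum_{j=1}^n p_jxp_j$, where $p_1,\ldots,p_n\in N$ are projections with sum $1$. Such a map is the average of $\Ad_{u},\ldots,\Ad_{u^n}$ for $u=\sum_j e^{2\pi ij/n}p_j$, so it is a unitary mixing operator of length $n$. Popa showed in \cite{P99} that if $[M:N]<\infty$, then every element of $\ker E$ can be averaged to zero in norm by unitaries of $N$. We are concerned with the cost of doing this for many elements at once.

For $0<\epsilon<1$, the paving size $\mathrm n(N\subseteq M;\epsilon)$ is the least $n$ with the following property: for every finite set $F\subseteq\ker E$ there is a paving operator $T$ of size $n$ over $N$ such that $\|Tx\|\leq\epsilon\|x\|$ for all $x\in F$. This invariant was introduced, along with several variants, in \cite{P23}. There Popa proved that
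\[
\mathrm n(N\subseteq M;\epsilon)\leq \lceil 16\epsilon^{-2}\rceil\cdot\lceil 4[M:N]\epsilon^{-2}\rceil,
\]
and posed the problem of calculating the paving size and its dependence on $\epsilon$ and on the index. Our answer is the following.

\begin{theorem}\label{main}
Let $N\subseteq M$ be II$_1$ factors with $[M:N]<\infty$. Let $n\geq 2$ and $c\geq 0$. The following are equivalent:
\begin{enumerate}[(i)]
\item
$c\geq 2\sqrt{n-1}/n$.
\item
There is a net $(T_\lambda)_\lambda$ of paving operators of size $n$ over $N$ such that $\limsup_\lambda\|T_\lambda x\|\leq c\|x\|$ for all $x\in\ker E$.
\item
For each $c'>c$ and each finite set $F\subseteq N$ of selfadjoint elements of trace zero, there is a unitary mixing operator $T$ of length $n$ such that $\|Tx\|\leq c'\|x\|$ for all $x\in F$.
\end{enumerate}
\end{theorem}

That (ii) implies (iii) is immediate, and the proof that (iii) implies (i) is short and elementary. Most of the work goes into showing that (i) implies (ii). The constant in (i) is the one found by Popa and Vaes \cite{PV} for pavings over ultrapowers of singular masas. Their estimate holds in a tracial ultrapower, where corners of small trace are invisible. Here those corners have to be controlled in norm as well.

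\begin{corollary}\label{size}
Let $N\subseteq M$ be II$_1$ factors with $[M:N]<\infty$. Let $0<\epsilon<1$ and set $\nu=2(1+\sqrt{1-\epsilon^2})/\epsilon^2$. Then
\[
\nu\leq \mathrm n(N\subseteq M;\epsilon)\leq\lfloor\nu\rfloor+1\leq 4\epsilon^{-2}.
\]
In particular, $\mathrm n(N\subseteq M;\epsilon)=\lceil\nu\rceil$ whenever $\nu$ is not an integer. The same is true if paving operators are replaced by unitary mixing operators with unitaries in $N$.
\end{corollary}

When $\nu$ is an integer, we do not decide between the values $\nu$ and $\nu+1$.

Recall from \cite{HKPR} that a unital inclusion of C*-algebras $B\subseteq A$, with a faithful trace on $A$, is selfless if for some C*-probability space $C\neq\C$ the reduced free product $A*C$ has a state preserving embedding in a norm ultrapower of $A$ which is the diagonal embedding on $A$ and sends $C$ into the ultrapower of $B$. The case $B=A$ is Robert's notion of a selfless C*-algebra \cite{R25}. Our method also yields the following.

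\begin{corollary}\label{selfless}
An inclusion $N\subseteq M$ of II$_1$ factors with separable preduals is selfless if and only if $N'\cap M=\C$ and $[M:N]<\infty$.
\end{corollary}

Robert has recently proved that infinite dimensional, simple, unital, monotracial C*-algebras with strict comparison are selfless \cite{R26}. For $N=M$, his theorem gives Corollary \ref{selfless} and the implication from (i) to (ii). His proof also applies strict comparison in the norm ultrapower, and we claim no novelty for that case. Bell \cite{Bell} has shown that strict comparison passes to finite index extensions. These results produce free elements in the ultrapower of the larger algebra, while for paving they must come from the smaller one. Selflessness was previously obtained for certain $\mathcal Z$-stable, purely infinite and free product inclusions in \cite{HKPR}, building on the Toeplitz method of Ozawa \cite{Oz}, which we also use.

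Our proof has some resemblance to that of the simultaneous averaging theorem of Chand, Robert and Sutradhar \cite{CRS}. They pass to the bidual, treat its finite part with the trace and its properly infinite part with Zsid\'o's approximation of states by inner operators, and assemble local solutions by means of the center. Their argument gives no bound on the number of unitaries. To obtain one, we work in the norm ultrapower. The counterpart of the finite part is the tracial ultrapower, where Popa's free independence theorem applies. The role of the properly infinite part is played by the trace-kernel ideal, on which we prove an analogue of Zsid\'o's lemma. This ideal is not a direct summand, so we join the two solutions along a central positive element instead of a central projection. The outcome is Theorem \ref{normfree} below.

\section{Preliminaries on ultrapowers and free independence}

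It costs nothing to work with C*-algebras. Let $B\subseteq A$ be a unital inclusion of C*-algebras and $\tau$ a faithful tracial state on $A$. We regard $A$ as a subalgebra of $M=\pi_\tau(A)''$, and we let $N$ be the weak closure of $B$. We make the following standing assumptions:
\begin{enumerate}[(H1)]
\item
$N$ and $M$ are II$_1$ factors, and $P=N'\cap M$ is finite dimensional and contained in $A$.
\item
There are a $\tau$-preserving conditional expectation $E_B\colon A\to B$ and a constant $K$ such that $a\leq KE_B(a)$ for all $a\in A_+$.
\item
If $a,b\in B_+$ and $d_\tau(a)<d_\tau(b)$, then $a$ is Cuntz subequivalent to $b$. Here $d_\tau(a)=\lim_k\tau(a^{1/k})$.
\end{enumerate}
These hold when $B=N$ and $A=M$ are II$_1$ factors with $[M:N]<\infty$. Indeed, $P$ is then finite dimensional \cite{Jones}, (H2) is the Pimsner--Popa inequality \cite{PP}, and (H3) follows from the comparison of projections in $N$.

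Fix a free ultrafilter $\U$ on $\N$. Let $B^\U\subseteq A^\U$ be the norm ultrapowers, with the limit trace still denoted by $\tau$, and set
\[
J_A=\{x\in A^\U:\tau(x^*x)=0\},\qquad J_B=J_A\cap B^\U.
\]
By Kaplansky's density theorem, $\cM=A^\U/J_A$ and $\cN=B^\U/J_B$ are the tracial ultrapowers of $M$ and $N$ (see \cite[Theorem 3.3]{KR}). We write $x\mapsto\bar x$ for the quotient map. It is injective on $A$.

If a C*-algebra with a faithful trace contains $(P,\tau)$ unitally, we write $E$ for its trace preserving expectation onto $P$. For $x\in A^\U$ we set $E(x)=E(\bar x)$. Thus $E$ vanishes on $J_A$. Notice also that $P$ commutes with $B^\U$.

We use Kirchberg's $\epsilon$-test \cite[Lemma 3.1]{KR} in the following form. Consider finitely many unknowns in a fixed ball of $B^\U$, some of which may be required to be positive. Impose countably many conditions, each asking for the vanishing of a $*$-polynomial in the unknowns with coefficients in $A^\U$, or of the trace of such a polynomial. If every finite set of these conditions can be met with arbitrarily small error, then all of them can be met exactly.

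The next lemma is the only place where (H2) is used. The index is used in a similar way in \cite{P23}.

\begin{lemma}[Cf. {\cite[Section 4]{KR}}]\label{unit}
An approximate unit of $J_B$ is also an approximate unit of $J_A$. Moreover, for each separable C*-subalgebra $D\subseteq A^\U$ there is a positive contraction $e\in J_B$ that commutes with $D$ and satisfies $ex=x$ for all $x\in D\cap J_A$.
\end{lemma}
\begin{proof}
Extend $E_B$ coordinatewise to $A^\U$. Let $(k_\alpha)_\alpha$ be an approximate unit of $J_B$ and let $x\in J_A$. The positive element $E_B(xx^*)$ has trace zero, so it lies in $J_B$. Hence
\[
\|(1-k_\alpha)x\|^2\leq K\|(1-k_\alpha)E_B(xx^*)(1-k_\alpha)\|\to 0.
\]
This proves the first assertion. By \cite[Theorem 1]{Arv}, the convex hull of the $k_\alpha$ contains an approximate unit of $J_A$ which is quasicentral in $A^\U$. Now apply the $\epsilon$-test to the conditions $\tau(e)=0$, $ed=de$ and $ex=x$, with $d$ and $x$ in countable dense subsets of $D$ and $D\cap J_A$.
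\end{proof}

Let $L\supseteq P$ be a C*-algebra with a faithful trace, and let $P\subseteq C\subseteq L$ be a C*-subalgebra. We say that a selfadjoint $y\in L$ is \emph{free from $C$ over $P$} if $y$ commutes with $P$, $E$ is scalar valued on $C^*(1,y)$, and $C$ and $C^*(P,y)$ are free with respect to $E$. The traces of all polynomials in $C$ and $y$ are then determined by the trace on $C$ and the distribution of $y$. Since the trace is faithful, so are their norms. When $y$ is a standard semicircular element, $C^*(C,y)$ is the reduced amalgamated free product
\[
\cS(C)=C*_P\big(P\otimes C([-2,2])\big),
\]
with $y$ corresponding to the canonical semicircular generator. The algebra $\cS(C)$ is defined for every $C\supseteq P$ with a faithful trace, and it again has a faithful trace.

\begin{lemma}[Cf. \cite{PV}]\label{compression}
Let $f$ be a projection of trace $r\leq 1/2$ which is free from $C$ over $P$. Then $\|fxf\|\leq 2\sqrt{r(1-r)}\,\|x\|$ for all $x\in C\cap\ker E$.
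\end{lemma}
\begin{proof}
Assume that $\|x\|\leq 1$. The algebra $C^*(C,f)$ acts faithfully on its $L^2$-space $H$. This space is spanned by $P$ and the alternating words in $f-r$ and $C\cap\ker E$, multiplied on the right by elements of $P$. Let $H_1$ be the closed span of the words that begin with a letter from $C\cap\ker E$. Let $H_0$ be the closed span of $P$ and the words that begin with $f-r$. By freeness, $H=H_0\oplus H_1$, and
\[
xH_0\subseteq H_1,\qquad (f-r)H_1\subseteq H_0.
\]
If $Q$ is the projection onto $H_1$, then $QfQ=rQ$, and so $\|Qf\|\leq\sqrt r$.

Define isometries $V,W\colon H\to H\oplus H$ by $V\zeta=(x\zeta,(1-x^*x)^{1/2}\zeta)$ and $W\zeta=(\zeta,0)$. Then $VH_0\perp WH_0$. Let $Z$ be the projection onto $VH_0$. For unit vectors $\xi,\eta\in fH$ we have
\[
\|(1-Z)V\xi\|=\|Q\xi\|\leq\sqrt r,\qquad \|ZW\eta\|=\|ZWQ\eta\|\leq\sqrt r.
\]
Write these two norms as $\sin\alpha$ and $\sin\beta$, where $0\leq\alpha,\beta\leq\theta:=\arcsin\sqrt r\leq\pi/4$. Then
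\[
|\langle x\xi,\eta\rangle|=|\langle V\xi,W\eta\rangle|\leq\cos\alpha\sin\beta+\sin\alpha\cos\beta\leq\sin 2\theta=2\sqrt{r(1-r)}.\qedhere
\]
\end{proof}

We shall rely on two results from the literature. The first is Popa's free independence theorem \cite[Theorem 0.1]{P14}. Its hypothesis $N\not\prec_M N'\cap M$ holds because $P$ is finite dimensional, and the relative commutant $\cN'\cap\cM$ appearing in it is $P$.

\begin{lemma}\label{popa}
Let $P\subseteq C\subseteq\cM$ be a separable C*-subalgebra. There is a diffuse abelian von Neumann subalgebra of $\cN$ all of whose selfadjoint elements are free from $C$ over $P$.
\end{lemma}

The second is the universal property of Toeplitz--Pimsner algebras \cite{Pim}. The universal C*-algebra generated by $C$ and an element $\ell$ with $\ell^*x\ell=E(x)$ for $x\in C$ is $C*_P(P\otimes\mathcal T)$, where $\mathcal T$ is the Toeplitz algebra with its vacuum state; see \cite[Example 4.6.11 and Exercise 4.8.1]{BO} or \cite[Theorem 2.2]{GKMP}. By \cite{BD}, its subalgebra $C^*(C,\ell+\ell^*)$ is $\cS(C)$. This gives the following.

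\begin{lemma}\label{pimsner}
Let $C\supseteq P$ be a C*-algebra with a faithful trace, and let $\pi\colon C\to B(H)$ be a unital representation. Suppose that $V\in B(H)$ satisfies $V^*\pi(x)V=\pi(E(x))$ for all $x\in C$. Then $\pi$ extends to a representation of $\cS(C)$ that sends the semicircular generator to $V+V^*$.
\end{lemma}

\section{Proofs of Theorem \ref{main} and Corollaries \ref{size} and \ref{selfless}}

The upper bound in Theorem \ref{main} comes from the following norm version of Lemma \ref{popa}.

\begin{theorem}\label{normfree}
Assume (H1)--(H3). Let $P\subseteq A_0\subseteq A$ be a separable C*-subalgebra. Then there exists a selfadjoint $w\in B^\U$ such that
\begin{enumerate}[(a)]
\item
$\bar w$ is a standard semicircular element, free from $A_0$ over $P$,
\item
the quotient map $A^\U\to\cM$ is isometric on $C^*(A_0,w)$.
\end{enumerate}
In particular, $C^*(A_0,w)\cong\cS(A_0)$.
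\end{theorem}

We need two lemmas for its proof. The first says that $E$ is inner when viewed from the ideal $J_B$. It is analogous to Zsid\'o's lemma \cite[Lemma 6]{CRS}.

\begin{lemma}\label{zsido}
Let $P\subseteq D\subseteq A^\U$ be a separable C*-subalgebra, and let $e\in J_B$ be a positive contraction. Then there is $v\in J_B$ such that $v^*dv=E(d)e$ for all $d\in D$.
\end{lemma}
\begin{proof}
Since $P$ commutes with $B^\U$, it is enough to find $v\in B^\U$ with $v^*v=e$ and $v^*dv=0$ for all $d\in D\cap\ker E$. Such a $v$ lies in $J_B$. By the $\epsilon$-test, it is enough to solve these equations approximately, with $\|v\|\leq 2$, for finitely many $d_1,\ldots,d_m\in D\cap\ker E$.

Let $0<\eta<1$. By Lemmas \ref{popa} and \ref{compression}, there is a nonzero projection $f\in\cN$, of small trace, such that $\|f\bar d_if\|<\eta$ for all $i$. Lift $f$ to a positive contraction $f_0\in B^\U$. Since $J_B$ contains an approximate unit of $J_A$ (Lemma \ref{unit}), there is a positive contraction $k\in J_B$ such that $a=f_0(1-k)$ satisfies
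\[
\|a^*d_ia\|<\eta\qquad (i=1,\ldots,m).
\]
Set $b=a^*a$. Then $\bar b=f$.

Represent $b$ and $e$ by sequences $(b_l)_l$ and $(e_l)_l$ of positive contractions in $B$. Along $\U$ we have
\[
d_\tau((e_l-\eta)_+)\leq\frac{\tau(e_l)}{\eta}\to 0,\qquad d_\tau((b_l-\tfrac12)_+)\geq\tau((b_l-\tfrac12)_+)\to\frac{\tau(f)}2>0.
\]
By (H3), for $\U$-almost all $l$ there is $r_l\in B$ with
\[
\|r_l^*(b_l-\tfrac12)_+r_l-(e_l-\eta)_+\|<\eta.
\]
Let $g$ be the nonnegative continuous function on $[0,1]$ with $tg(t)^2=(t-\frac12)_+$, and set $y_l=g(b_l)r_l$. Since $g(t)^2\leq 2(t-\frac12)_+$, we have $\|y_l\|^2\leq 2(1+\eta)\leq 4$. Also, $\|y_l^*b_ly_l-e_l\|\leq 2\eta$. Let $y\in B^\U$ be the class of $(y_l)_l$ and put $v=ay$. Then $\|v\|\leq2$, $\|v^*v-e\|\leq 2\eta$, and $\|v^*d_iv\|\leq 4\eta$ for all $i$.
\end{proof}

The second lemma arranges for $e$ to be central, also with respect to $v$. The use of a slowly varying approximate unit is in the spirit of Voiculescu's argument in \cite{Voi}.

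\begin{lemma}\label{central}
Let $P\subseteq D\subseteq A^\U$ be a separable C*-subalgebra. There exist a positive contraction $h\in J_B$ and an element $v\in J_B$ such that
\begin{enumerate}[(a)]
\item
$h$ commutes with $D$, and $hx=x$ for all $x\in D\cap J_A$,
\item
$v^*dv=E(d)h$ for all $d\in D$,
\item
$hv=vh$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the $\epsilon$-test, it suffices to find, for each $m\in\N$, elements $h$ and $v$ that satisfy (a) and (b) and have $\|hv-vh\|\leq 2/m$.

Set $D_1=D$ and $e_0=0$. We define $e_j$, $v_j$ and $D_{j+1}$ recursively. Given $D_j$, which contains $e_{j-1}$, use Lemma \ref{unit} to choose a positive contraction $e_j\in J_B$ that commutes with $D_j$ and acts as a unit on $D_j\cap J_A$. Then $e_je_{j-1}=e_{j-1}$, so $f_j=e_j-e_{j-1}$ is a positive contraction in $J_B$. Use Lemma \ref{zsido} to choose $v_j\in J_B$ with
\[
v_j^*dv_j=E(d)f_j\qquad\text{for all }d\in C^*(D_j,e_j).
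\]
Finally, set $D_{j+1}=C^*(D_j,e_j,v_j)$.

If $x\in C^*(D_j,e_j)\cap J_A$, then $v_j^*x^*xv_j=E(x^*x)f_j=0$, so $xv_j=0$. Taking $x=v_i^*d$ with $i<j$, and then taking adjoints, we get
\begin{equation}\label{orth}
v_i^*dv_j=0\qquad(i\neq j,\ d\in D).
\end{equation}
Taking $x=e_i$, we get $e_iv_j=0$ for $i\leq j$. For $i>j$ we have $e_iv_j=v_j=v_je_i$, by the choice of $e_i$. For $i\leq j-2$ we have $f_je_i=0$, and hence $v_je_i=0$.

Put $\alpha_j=(m-j+1)/m$ and
\[
h=\frac1m\sum_{i=1}^me_i=\sum_{j=1}^m\alpha_jf_j,\qquad v=\sum_{j=1}^m\sqrt{\alpha_j}\,v_j.
\]
Condition (a) holds for each $e_i$, and therefore for $h$. Condition (b) follows from \eqref{orth}. The relations found above give
\[
hv_j=\frac{m-j}{m}v_j,\qquad v_jh=\frac{m-j}{m}v_j+\frac1mv_j(e_{j-1}+e_j).
\]
Using \eqref{orth} again, and that the $e_i$ commute with each other, we obtain
\[
(vh-hv)^*(vh-hv)=\frac1{m^2}\sum_{j=1}^m\alpha_jf_j(e_{j-1}+e_j)^2\leq\frac4{m^2}h.\qedhere
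\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{normfree}]
By Lemma \ref{popa}, there is a standard semicircular element $s\in\cN$ which is free from $A_0$ over $P$. Lift it to a selfadjoint $s_0\in B^\U$, and let $D=C^*(A_0,s_0)$. The image of $D$ in $\cM$ is
\[
\bar D=D/(D\cap J_A)=C^*(A_0,s)\cong\cS(A_0).
\]
Take $h$ and $v$ as in Lemma \ref{central}, and define
\[
w=v+v^*+(1-h)^{1/2}s_0.
\]
This is a selfadjoint element of $B^\U$ with $\bar w=s$, so (a) holds.

To prove (b), let $q$ be a noncommutative polynomial in one variable with coefficients in $A_0$. We must show that $\|q(w)\|\leq\|q(s)\|$. It suffices to show that
\begin{equation}\label{fibre}
\|\pi(q(w))\|\leq\|q(s)\|
\end{equation}
for every irreducible representation $\pi$ of $C^*(D,h,v)$. Since $h$ is central in this algebra, $\pi(h)$ is a scalar $\mu\in[0,1]$. If $\mu<1$, then $\pi$ vanishes on $D\cap J_A$ by Lemma \ref{central} (a), so $\pi|_D$ factors through $\bar D$. We distinguish three cases.

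\emph{The case $\mu=0$}. Here $\pi(v)=0$, because $v^*v=h$. Thus $\pi(q(w))=\pi(q(s_0))$, and \eqref{fibre} holds since $\pi|_D$ factors through $\bar D$.

\emph{The case $\mu=1$}. Here $\pi(w)=V+V^*$, where $V=\pi(v)$ satisfies $V^*\pi(a)V=\pi(E(a))$ for $a\in A_0$. By Lemma \ref{pimsner}, $\pi|_{A_0}$ extends to a representation of $\cS(A_0)\cong C^*(A_0,s)$ that sends $s$ to $\pi(w)$. This gives \eqref{fibre}.

\emph{The case $0<\mu<1$}. The operator $V=\mu^{-1/2}\pi(v)$ satisfies $V^*\pi(d)V=\pi(E(d))$ for $d\in D$. Let $s'$ be the semicircular generator of $\cS(\bar D)$. By Lemma \ref{pimsner}, the representation of $\bar D$ induced by $\pi$ extends to a representation of $\cS(\bar D)$ that sends $s'$ to $V+V^*$. This representation sends
\[
s''=\sqrt\mu\,s'+\sqrt{1-\mu}\,s
\]
to $\pi(w)$. Now $A_0$, $C^*(P,s)$ and $C^*(P,s')$ are free with respect to $E$. It follows that $A_0$ and $C^*(P,s,s')$ are free with respect to $E$, that $E$ is scalar valued on $C^*(1,s,s')$, and that $s$ and $s'$ are free in the usual sense. Hence $s''$ is again a standard semicircular element which is free from $A_0$ over $P$. As the trace of $\cS(\bar D)$ is faithful, $\|q(s'')\|=\|q(s)\|$, and \eqref{fibre} follows.
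\end{proof}

We turn to the statements in the introduction. Write $\rho_n=2\sqrt{n-1}/n$. From now on $B=N$ and $A=M$, so that $N^\U$ denotes the norm ultrapower of $N$.

\begin{proof}[Proof of Theorem \ref{main} (i) $\Rightarrow$ (ii)]
Let $F\subseteq\ker E$ be a finite set of nonzero elements and let $c'>\rho_n$. It suffices to find a paving operator $T$ of size $n$ over $N$ with $\|Tx\|\leq c'\|x\|$ for all $x\in F$, since these operators form the required net, indexed by the pairs $(F,c')$. Paving operators are contractive and $\rho_2=1$, so we may assume that $n\geq3$.

Choose $r\in(1/n,1/2]$ with $2\sqrt{r(1-r)}<c'$. Partition $\R$ into intervals $I_1,\ldots,I_n$ of semicircular measure $1/n$. Choose continuous functions $g_j\colon\R\to[0,1]$ such that $g_j=1$ on $I_j$ and $g_j$ vanishes outside an interval $I_j'$ of semicircular measure at most $r$.

Apply Theorem \ref{normfree} to $A_0=C^*(P,F)$. The spectral projection $f_j=1_{I_j'}(\bar w)\in\cN$ has trace at most $r$ and is free from $A_0$ over $P$. By Theorem \ref{normfree} (b) and Lemma \ref{compression},
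\[
\|g_j(w)xg_j(w)\|=\|g_j(\bar w)xg_j(\bar w)\|\leq\|f_jxf_j\|<c'\|x\|
\]
for all $j$ and all $x\in F$. Represent $w$ by a bounded sequence of selfadjoint elements of $N$. Some term $y$ of this sequence satisfies $\|g_j(y)xg_j(y)\|<c'\|x\|$ for all $j$ and all $x\in F$. The projections $p_j=1_{I_j}(y)\in N$ add up to $1$, and $p_j=p_jg_j(y)$. Therefore
\[
\Big\|\sum_{j=1}^np_jxp_j\Big\|=\max_j\|p_jxp_j\|<c'\|x\|\qquad(x\in F).\qedhere
\]
\end{proof}

Since $N$ is a factor, $E(x)=\tau(x)1$ for $x\in N$. Thus (ii) implies (iii). The remaining implication is a bound of Alon--Boppana type. We obtain it from a leave-one-out resolvent identity, a standard device in random matrix theory (see, e.g., \cite{SB}).

\begin{proof}[Proof of Theorem \ref{main} (iii) $\Rightarrow$ (i)]
Suppose that (iii) holds with $c<\rho_n$. Choose $c<c_1<c_2<\rho_n$, and set $z=(1+c_2)/2<1$. Choose $\delta>0$ so small that
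\[
\gamma=z-(1+c_1)(\tfrac12+\delta)>0.
\]
Let $k\in\N$, and let $e_1,\ldots,e_k\in N$ be orthogonal projections of trace $1/k$. For $S\subseteq\{1,\ldots,k\}$, put $q_S=\sum_{i\in S}e_i$. By (iii), there is $T=\sum_{j=1}^nt_j\Ad_{u_j}$ such that
\[
\|T(q_S)-\tau(q_S)1\|\leq c_1\|q_S-\tau(q_S)1\|\qquad\text{for all }S.
\]
Let $\Omega$ be the collection of those $S$ for which $|\tau(q_S)-\frac12|\leq\delta$. By Chebyshev's inequality, $2^{-k}|\Omega|\to1$ as $k\to\infty$. For $S\in\Omega$ we have $T(q_S)\leq z-\gamma$, so
\[
R_S=(z-T(q_S))^{-1}
\]
is defined and $0\leq R_S\leq1/\gamma$.

Let $W_i\in M_{n,1}(M)$ be the column with entries $\sqrt{t_j}\,e_iu_j^*$, so that $W_i^*W_i=T(e_i)$. Let $\Tr$ be the trace on $M_n(M)$ with $\Tr(1)=n$. For $S\in\Omega$, define
\[
a_i(S)=(z-1_S(i))\,\Tr(W_iR_SW_i^*)=(z-1_S(i))\,\tau(R_ST(e_i)).
\]
Then
\begin{equation}\label{sumone}
\sum_{i=1}^ka_i(S)=\tau\big(R_S(z-T(q_S))\big)=1,\qquad a_i(S)\leq\frac1{k\gamma}.
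\end{equation}

Suppose that $i\notin S$, and that both $S$ and $S'=S\cup\{i\}$ belong to $\Omega$. Set $Y=W_iR_SW_i^*$ and $Y'=W_iR_{S'}W_i^*$. These are positive elements in the corner of $M_n(M)$ given by the projection $1_n\otimes e_i$, whose trace is $n/k$. From $R_{S'}-R_S=R_SW_i^*W_iR_{S'}$ we get $Y'-Y=YY'$, that is, $Y=Y'(1+Y')^{-1}$. For every real $y\geq0$,
\[
\frac{zy}{1+y}-(1-z)y=1-\frac z{1+y}-(1-z)(1+y)\leq1-2\sqrt{z(1-z)}=:\beta.
\]
Note that $\beta=1-\sqrt{1-c_2^2}\geq0$. By functional calculus in the corner,
\begin{equation}\label{pair}
a_i(S)+a_i(S')=\Tr\big(zY-(1-z)Y'\big)\leq\frac{n\beta}k.
\end{equation}

For a fixed $i$, the subsets of $\{1,\ldots,k\}$ fall into $2^{k-1}$ pairs $\{S,S\cup\{i\}\}$ with $i\notin S$. At most $2^k-|\Omega|$ members of $\Omega$ have their partner outside $\Omega$. Summing $a_i(S)$ over all $i$ and all $S\in\Omega$, and using \eqref{sumone} and \eqref{pair}, we get
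\[
|\Omega|\leq2^{k-1}n\beta+\frac{2^k-|\Omega|}\gamma.
\]
Divide by $2^k$ and let $k\to\infty$. This gives $\beta\geq2/n$, or $c_2^2\geq1-(1-2/n)^2=\rho_n^2$, contrary to the choice of $c_2$.
\end{proof}

\begin{remark}
Suppose that $N$ and $M$ have separable preduals and that $[M:N]=\infty$. Then (ii) fails for every $n$ and every $c<1$. Otherwise, since paving operators over $N$ preserve $\ker E$, iteration would average each element of $\ker E$ to zero by unitaries of $N$. This is the relative Dixmier property, which in the separable case forces the index to be finite \cite{P99}. So the best constant in (ii) takes only the values $2\sqrt{n-1}/n$ and $1$, according as the index is finite or infinite.
\end{remark}

\begin{remark}
Corollary \ref{size} also bounds the paving size of a single element, and no smaller bound holds uniformly in the index. Indeed, paving norm one selfadjoint elements $x_1,\ldots,x_m\in N$ of trace zero simultaneously is the same as paving the single element $\mathrm{diag}(x_1,\ldots,x_m)$ over $N\subseteq M_m(N)$. For a fixed subfactor, the paving size of single elements may be smaller, and we do not compute it.
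\end{remark}

\begin{proof}[Proof of Corollary \ref{size}]
For $n\geq2$, we have $\rho_n\leq\epsilon$ if and only if $\epsilon^2n^2-4n+4\geq0$, which holds if and only if $n\geq\nu$. The same is true with strict inequalities. If $n>\nu$, then Theorem \ref{main} (ii), with $c=\rho_n<\epsilon$, provides for each finite set $F\subseteq\ker E$ a paving operator of size $n$ with $\|Tx\|\leq\epsilon\|x\|$ on $F$. Conversely, suppose that unitary mixing operators of length $n$ achieve this for every $F$. Then $n\geq2$, and Theorem \ref{main} (iii) holds with $c=\epsilon$. Hence $n\geq\nu$. Finally, $2\sqrt{1-\epsilon^2}\leq2-\epsilon^2$ gives $\nu+1\leq4\epsilon^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{selfless}]
If the inclusion is selfless, then every $x\in M$ can be averaged to $\tau(x)1$ by unitaries of $N$ \cite[Theorem 2.5 (iv)]{HKPR}. Hence $N'\cap M=\C$, and the index is finite by \cite{P99}.

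Conversely, assume that $P=\C$ and $[M:N]<\infty$. Let $s$ be the semicircular generator of $\cS(M)=M*C([-2,2])$. Let $G$ be a finite set of noncommutative polynomials in one variable with coefficients in $M$, and let $\epsilon>0$. Apply Theorem \ref{normfree} to the unital C*-algebra generated by the coefficients, and take a suitable term of a sequence representing $w$. We obtain a selfadjoint $w_{G,\epsilon}\in N$, of norm at most $2$, such that the norm and trace of $q(w_{G,\epsilon})$ are within $\epsilon$ of those of $q(s)$ for all $q\in G$. Let $\mathcal V$ be an ultrafilter on the directed set of pairs $(G,\epsilon)$ that contains all tails. Then $s\mapsto(w_{G,\epsilon})_{G,\epsilon}\in N^{\mathcal V}$ extends the diagonal embedding of $M$ to a trace preserving embedding of $\cS(M)$ in $M^{\mathcal V}$, as required.
\end{proof}

The second half of this proof shows more generally that every inclusion $B\subseteq A$ satisfying (H1)--(H3) with $P=\C$ is selfless.

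\end{document}
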